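\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\ol}{\overline}
\newcommand{\p}{\partial}
\newcommand{\bn}{\ol\nabla}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\divr}{div}

\title[Fixed angle inverse scattering without symmetry]{Fixed angle inverse scattering in a Riemannian metric without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a potential from plane wave measurements in a known Riemannian metric. We prove that a single plane wave determines a generic smooth potential supported in a ball, among all smooth potentials supported in that ball. We assume that the wave has no caustics and that the metric is nontrapping with injective X-ray transform. The result appears to be new even for the Euclidean metric. Given a strictly convex function, we also prove that every potential is determined by finitely many waves without caustics whose directions of propagation are positively dependent at each point. This contains the two-wave uniqueness theorem of Ma and Salo. Neither result assumes any symmetry.
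\end{abstract}

\maketitle

\section{Introduction}

The fixed angle inverse scattering problem asks whether a potential is determined by its response to one incident plane wave. Rakesh and Salo \cite{RS1,RS2} showed that in Euclidean space two waves from opposite directions suffice. Ma and Salo \cite{MS} extended this to metrics with a symmetry that makes the two wave fronts coincide. In this article we dispense with the symmetry and, for generic potentials, also with the second wave.

Let $B$ be the open unit ball in $\R^n$, $n\ge2$, and let $g$ be a smooth metric with
\begin{equation}\label{euc}
g_{jk}(x)=\delta_{jk}\quad\text{for }|x|\ge1.
\end{equation}
Write $\Box=\p_t^2-\Delta_g$. Let $\D$ be the Fr\'echet space of real smooth functions on $\R^n$ supported in $\ol B$. For $q\in\D$ and $\theta\in S^{n-1}$, let $U_q^\theta$ solve
\[
(\Box+q)U_q^\theta=0\ \text{ in }\R^{n+1},\qquad U_q^\theta=\delta(t-x\cdot\theta)\ \text{ for }t<-1.
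\]
The measurement is
\[
\mathcal F^\theta_T(q)=U_q^\theta|_{\p B\times(-\infty,T)}.
\]

The \emph{rays} of this wave are the geodesics $t\mapsto\Phi_\theta(z,t)$, $z\in\theta^\perp$, that equal $z+t\theta$ for $t\le-1$. We say that $\theta$ has \emph{no caustics} if
\begin{equation}\label{nc}
\Phi_\theta:\Phi_\theta^{-1}(B')\to B'\text{ is a diffeomorphism for some ball }B'=\{|x|<r\},\ r>1.
\end{equation}
The arrival time $\omega_\theta\in C^\infty(B')$ is then defined by $\omega_\theta(\Phi_\theta(z,t))=t$. We will use one or the other of the following conditions:
\begin{gather}
(\ol B,g)\text{ is nontrapping and its geodesic X-ray transform is injective on }\D;\label{xray}\\
(\ol B,g)\text{ has a smooth strictly convex function without critical points.}\label{cvx}
\end{gather}
Note that $\p B$ is strictly convex by \eqref{euc}. Condition \eqref{xray} holds if $(\ol B,g)$ is simple, by work of Mukhometov (see \cite{Sh}). It also holds if $n\ge3$ and \eqref{cvx} holds \cite{UV,PSUZ}.

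Our first theorem uses one measurement. A set is \emph{residual} if it contains a countable intersection of open dense sets. For $0<\delta\le1$, let $\D_\delta$ consist of the elements of $\D$ supported in $\{1-\delta\le|x|\le1\}$.

\begin{thm}\label{thm1}
Let $g$ satisfy \eqref{euc} and \eqref{xray}, and let $\theta$ have no caustics. There is $T>0$ such that the set
\[
\mathcal G=\{q\in\D:\ \text{if }p\in\D\text{ and }\mathcal F_T^\theta(p)=\mathcal F_T^\theta(q),\text{ then }p=q\}
\]
is residual in $\D$. More generally, if $\mathcal K\subset\D$ is a countable union of compact sets and $0<\delta\le1$, then $\mathcal K+h\subset\mathcal G$ for all $h$ in a residual subset of $\D_\delta$.
\end{thm}

The competitor $p$ is arbitrary in $\D$. It need not be generic, close to $q$, or subject to an a priori bound. In the second statement $\mathcal K$ may be any finite dimensional family, or a whole Gevrey class. Thus one arbitrarily small perturbation near $\p B$ moves all of $\mathcal K$ into $\mathcal G$.

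The theorem applies to all metrics satisfying \eqref{euc} that are $C^2$-close to the Euclidean one, and for $n\ge3$ to all the metrics in \cite{MS}. In the Euclidean case, the equivalence of time and frequency domain data \cite{RS2} shows that a generic $q\in\D$ is determined within $\D$ by its scattering amplitude at one incident direction.

Our second theorem concerns all potentials.

\begin{thm}\label{thm2}
Let $g$ satisfy \eqref{euc} and \eqref{cvx}, and let $\theta_1,\dots,\theta_m$ have no caustics. Assume that there are positive functions $c_j\in C^\infty(\ol B)$ with
\begin{equation}\label{bal}
\sum_{j=1}^m c_j\,d\omega_{\theta_j}=0\quad\text{in }\ol B.
\end{equation}
There is $T>0$ such that if $q_1,q_2\in\D$ and $\mathcal F_T^{\theta_j}(q_1)=\mathcal F_T^{\theta_j}(q_2)$ for all $j$, then $q_1=q_2$.
\end{thm}

The hypotheses of \cite[Theorem 1.1]{MS} are \eqref{euc}, \eqref{cvx}, and the existence of a solution of $|d\omega|_g=1$ that equals $x_n$ to infinite order on $\p B$. By \cite[Lemma A.1]{MS}, the directions $\pm e_n$ then have no caustics and $\omega_{\pm e_n}=\pm\omega$. So that theorem is the case $m=2$, $c_1=c_2=1$ of Theorem \ref{thm2}. Its symmetry hypothesis is lost under general small perturbations of $g$, whereas \eqref{bal} can be stable.

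\begin{cor}\label{cor}
Let $g$ satisfy \eqref{euc}. The conclusion of Theorem \ref{thm2} holds in each of the following cases.
\begin{enumerate}
\item[(a)] The metric is Euclidean, and $0$ is in the convex hull of $\theta_1,\dots,\theta_m$.
\item[(b)] The origin is an interior point of this convex hull (one may take $m=n+1$), and $g$ is sufficiently $C^2$-close to the Euclidean metric.
\item[(c)] Condition \eqref{cvx} holds, no direction has caustics, and $\theta_1,\dots,\theta_m$ is a suitable finite set depending only on $g$.
\item[(d)] We have $n=2$, and all the hypotheses of Theorem \ref{thm2} other than \eqref{cvx} hold.
\end{enumerate}
\end{cor}

In particular, in the plane the convexity assumption of \cite{MS} is redundant.

\subsection{Discussion and relation to earlier work}

For one wave in Euclidean space, uniqueness is known for the zero potential \cite{BLM}, for small potentials \cite{St,B+}, and under symmetry or horizontal control conditions \cite{RS1,RS2}. The result closest to Theorem \ref{thm1} is due to Stefanov \cite{St}. It gives uniqueness in $\R^3$ for generic \emph{pairs} of potentials and \emph{local} uniqueness near a generic potential. These statements leave open whether a generic potential shares its data with a distant one. Theorem \ref{thm1} excludes this. Uniqueness for all potentials in the Euclidean case has been claimed in \cite{Ra,Si}. The problem is still listed as unresolved in the later article \cite{Ma}, and we do not use these claims.

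For variable metrics, \cite{MPS} treats sound speeds close to constant and \cite{ORS1} distinguishes the Euclidean metric from all others. In \cite{ORS2}, principal coefficients are recovered from plane waves together with so-called complementary solutions, which continue each wave across its front. Theorem \ref{thm2} uses plane waves only. Time-dependent potentials are recovered from a one-parameter family of waves in \cite{FO}.

We do not prove that $\mathcal G=\D$, which is the natural conjecture. Likewise, for two opposite waves and a metric without the symmetry of \cite{MS}, we obtain only the generic statement. Genericity is meant in the sense of Baire, and our proof uses that both potentials are supported in the same ball. Stability is not addressed.

Let us outline the proofs. For Theorem \ref{thm1} we add to $q$ a weak bump of width $1/\lambda$ just inside a point $y\in\p B$. When the plane wave hits the bump, a spherical wave is emitted. We test the equation for $U_p-U_q$ against a second spherical wave, launched just outside $B$ and just after the front has passed. By causality this wave never meets the front, so possible oscillations of $p$ cannot imitate the bump. The pairing yields weighted averages of the X-ray transform of $p-q$ over geodesics from $y$, and a uniqueness lemma for a wedge shows that the transform vanishes. The Baire category theorem finishes the proof. Extracting ray transforms from high frequency waves goes back to \cite{RSy}, and waves concentrating at a point were studied in \cite{Ge}. In \cite{HLO} a single measurement is made informative by designing the source. Here the source is a plain plane wave, and the unknown potential plays that role.

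Theorem \ref{thm2} follows the Bukhgeim--Klibanov method \cite{BK,BY}, and uses the idea from \cite{RS1} of cancelling the boundary terms on the wave front. The new observation is that these terms are linear in $d\omega_\theta$. If the Carleman estimate is applied to the derivative of $U_{q_1}-U_{q_2}$ along the rays, the traces on all the fronts are known multiples of $q_1-q_2$. Then \eqref{bal} cancels the leading terms even though the fronts do not match.

Section \ref{s2} treats the forward problem. Section \ref{s3} contains two lemmas on concentrated waves, and Theorem \ref{thm1} is proved in Section \ref{s4}. Section \ref{s5} gives the Carleman estimates, and Theorem \ref{thm2} is proved in Section \ref{s6}. Corollary \ref{cor} is proved in Appendix \ref{sA}.

\section{The forward problem}\label{s2}

Fix a direction $\theta$ without caustics and drop it from the notation. Integrals in $x$ are taken with respect to the Riemannian volume.

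\subsection{Progressing wave expansion}

By the Gauss lemma, $X=\nabla\omega$ is the velocity field of the rays. Thus $|X|=1$ and $\nabla_XX=0$. A shortest curve from the plane $\{x\cdot\theta=-r\}$ to $x\in B'$ is a ray, so $\omega(x)+r$ is the distance from $x$ to this plane. In particular
\begin{equation}\label{lip}
|\omega(x)-\omega(x')|\le d_g(x,x'),\qquad x,x'\in B'.
\end{equation}
We use the coordinates $(x,s)$, where $s=t-\omega(x)$. In these coordinates $d$, $\nabla$, $X$ and $\Delta=\Delta_g$ act in $x$ with $s$ fixed, and
\begin{equation}\label{box}
\Box=2\p_sL-\Delta,\qquad L=X+\tfrac12\Delta\omega.
\end{equation}
The operator $L$ is formally skew-adjoint. The next lemma is standard; compare \cite[Lemma 2.1]{MS}. Here $H$ is the Heaviside function.

\begin{lem}\label{rep}
In $B'\times\R$ one has $U_q=a(x)\delta(s)+u_q(x,s)H(s)$, where $a>0$ is smooth and independent of $q$, and $u_q$ is smooth for $s\ge0$. Moreover,
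\[
(\Box+q)u_q=0\ \text{ for }s\geq0,\qquad 2Lu_q(\,\cdot\,,0)=(\Delta-q)a.
\]
\end{lem}

\begin{proof}
Solve $La=0$, $2La_0=(\Delta-q)a$ and $2La_{k+1}=(\Delta-q)a_k$ along the rays, with $a=1$ and $a_k=0$ until the ray meets $\ol B$. Borel's lemma gives $\tilde u\sim\sum a_ks^k/k!$ such that $\tilde U=a\delta(s)+\tilde uH(s)$ satisfies $(\Box+q)\tilde U\in C^\infty(B'\times\R)$.

By propagation of singularities and \eqref{nc}, the wave front set of $U_q-\tilde U$ over $B'$ is conormal to $\{s=0\}$. This difference is microlocally smooth along each ray until the ray meets $\ol B$. By propagation of singularities again, it is smooth in $B'\times\R$. It vanishes for $s<0$ by finite speed of propagation, and the lemma follows.
\end{proof}

\subsection{The exterior region and late times}

\begin{lem}\label{ext}
If $\mathcal F_T(p)=\mathcal F_T(q)$, then $U_p=U_q$ for $|x|>1$ and $t<T$.
\end{lem}

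\begin{proof}
Convolve $U_p-U_q$ in $t$ with a test function supported in $(0,\infty)$. For $t<T$ the result is a smooth solution of the exterior Dirichlet problem with zero initial and boundary data. It vanishes by the energy estimate.
\end{proof}

Suppose that $(\ol B,g)$ is nontrapping, and let $T_0$ be larger than the length of every geodesic in $\ol B$. A geodesic that leaves $\ol B$ never returns. Propagation of singularities therefore gives the following well-known fact.
\begin{equation}\label{huy}
\parbox{0.85\textwidth}{For $q\in\D$, the Schwartz kernel of the solution operator for the Cauchy problem for $\Box+q$ is smooth near $\ol B\times\ol B\times\{|t|\ge T_0\}$.}
\end{equation}
On compact sets, each $C^k$ bound for this kernel or for $u_q$ depends on only finitely many derivatives of $q$. These bounds are thus uniform on bounded subsets of $\D$.

\section{Concentrated waves}\label{s3}

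Assume that $(\ol B,g)$ is nontrapping. Fix $y\in\p B$, $t_0\in\R$ and $T>t_0+T_0$, and recall that $g(y)$ is Euclidean. For a continuous function $f$ supported in $\ol B$, put
\[
J_yf(\xi)=\int_0^\infty f(\gamma_\xi(t))\,dt,\qquad \xi\in\R^n\setminus0,
\]
where $\gamma_\xi$ is the geodesic starting at $y$ with velocity $\xi/|\xi|$. For real $F\in C_c^\infty(\R^{n+1})$, put
\[
F_\lambda(x,t)=\lambda^{1+n/2}F\big(\lambda(x-y),\lambda(t-t_0)\big),\qquad
\tilde F(\xi)=\iint e^{-ix\cdot\xi+it|\xi|}F(x,t)\,dx\,dt,
\]
with Lebesgue measure in the last integral. The functions $F_\lambda$ are bounded in $L^1_tL^2_x$.

\begin{lem}\label{lim}
Let $F,G\in C_c^\infty(\R^{n+1})$ be real, and let $b_\lambda,p_\lambda\in\D$ be bounded in $L^\infty$. Suppose that $Z_\lambda,V_\lambda$ are real, vanish for $t<t_0-1$, and for $t\le T$ satisfy
\[
(\Box+b_\lambda)Z_\lambda=F_\lambda+o(1),\qquad(\Box+p_\lambda)V_\lambda=G_\lambda
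\]
as $\lambda\to\infty$, where $o(1)$ refers to $L^1_tL^2_x$. Let $\chi\in C^\infty(\R)$ equal $1$ for $t\le t_0+T_0$ and $0$ for $t\ge T$. Then
\[
\iint\chi f\,\p_tZ_\lambda\,\p_tV_\lambda\ \longrightarrow\ \frac1{2(2\pi)^n}\re\int J_yf(\xi)\,\tilde F(\xi)\,\ol{\tilde G(\xi)}\,d\xi.
\]
\end{lem}

\begin{proof}
The energies of $Z_\lambda$ and $V_\lambda$ are bounded, so by approximation we may assume that $f$ is smooth. By finite speed of propagation we may regard $B$ as a subset of a large torus, flat outside $B$. There $A=(1-\Delta)^{1/2}$ is a real, self-adjoint, classical pseudodifferential operator with principal symbol $|\xi|_g$.

For $\phi\in L^2(\R^n)$, let $\phi^\lambda=\lambda^{n/2}\phi(\lambda(\,\cdot-y))$, cut off smoothly to a fixed neighbourhood of $y$. Then $\phi^\lambda\rightharpoonup0$ in $L^2$. If $Q$ is a classical operator of order $k$ with principal symbol $\varsigma$, and $\hat\phi\in C_c^\infty(\R^n\setminus0)$, rescaling gives
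\begin{equation}\label{psi}
\lambda^{-k}Q\phi^\lambda=(\varsigma(y,D_x)\phi)^\lambda+o(1)\quad\text{in }L^2.
\end{equation}
Taking $Q=A$ and using Duhamel's formula, we get for fixed $t$
\begin{equation}\label{short}
e^{itA/\lambda}\phi^\lambda=(e^{it|D_x|}\phi)^\lambda+o(1)\quad\text{in }L^2.
\end{equation}
By density, \eqref{short} and the case $k=0$ of \eqref{psi} hold for all $\phi\in L^2$.

Let $Z^0_\lambda$ be the forward solution of $(\Box+1)Z^0_\lambda=F_\lambda$. Since $A^{-1}$ is compact,
\[
\|Z_\lambda^0(t)\|_{L^2}\le\int\|A^{-1}F_\lambda(t')\|_{L^2}\,dt'\to0.
\]
Hence $(\Box+b_\lambda)(Z_\lambda-Z_\lambda^0)=o(1)$, and the energy of $Z_\lambda-Z^0_\lambda$ tends to zero. For $t>t_0+C/\lambda$,
\[
\p_tZ_\lambda^0(t)=\re z(t),\qquad z(t)=e^{-i(t-t_0)A}\int e^{i(t'-t_0)A}F_\lambda(t')\,dt'.
\]
By \eqref{short}, $z(t_0)=\phi^\lambda+o(1)$ with $\hat\phi=\tilde F$. Define $v(t)$ in the same way from $G$. Up to $o(1)$, the integral in the lemma equals
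\[
\frac12\re\int_{t_0}^T\chi(t)\Big(\int fz\ol v+\int fzv\Big)\,dt.
\]

By Egorov's theorem \cite[Chapter VIII]{Ta}, $e^{itA}fe^{-itA}$ is a classical operator of order zero, whose principal symbol at $(y,\xi)$ is $f(\gamma_\xi(t))$. So \eqref{psi} gives
\[
\int fz(t)\ol{v(t)}\to(2\pi)^{-n}\int f(\gamma_\xi(t-t_0))\,\tilde F(\xi)\ol{\tilde G(\xi)}\,d\xi.
\]
By dominated convergence, this term produces the stated limit. For the other term we use
\[
\frac d{dt}\int f(A^{-1}z)v=-2i\int fzv-i\int\big([A,f]A^{-1}z\big)v.
\]
The operators $A^{-1}$ and $[A,f]A^{-1}$ are compact, and $z(t)\rightharpoonup0$. An integration by parts in $t$ shows that this term tends to zero.
\end{proof}

Given a Euclidean unit vector $e$, define the wedge
\[
\mathcal W=\{(x,t)\in\R^{n+1}:\ x\cdot y>0,\ t-e\cdot x>1\}.
\]
The next lemma is a statement of Reeh--Schlieder type.

\begin{lem}\label{wedge}
Let $\beta\in L^1(\R^n)$. If $\Psi(x,t)=\re\int\beta(\xi)e^{i(x\cdot\xi-t|\xi|)}\,d\xi$ vanishes in $\mathcal W$, then $\beta=0$.
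\end{lem}

\begin{proof}
Write $\Psi=\int e^{i(x\cdot\xi+tk)}\,d\mu(\xi,k)$. Here $\mu$ is a finite measure on the cone $|k|=|\xi|$, with density $\beta(\xi)/2$ on the lower sheet and $\ol{\beta(-\xi)}/2$ on the upper sheet. With $s=t-e\cdot x$, the phase is $x\cdot(\xi+ke)+sk$. Let $\eta$ be the projection of $\xi+ke$ onto $y^\perp$, so that $|\eta|\le2|k|$ on the cone.

Take $\zeta\in C_c^\infty(y^\perp\setminus0)$, and define $\Psi_\zeta$ by replacing $\mu$ with $\zeta(\eta)\mu$. This is a convolution of $\Psi$ along $y^\perp$ with $s$ fixed, so $\Psi_\zeta$ vanishes in $\mathcal W$.

Fix $x$ with $x\cdot y>0$. Then $\Psi_\zeta=\int e^{isk}\,d\mu_x(k)$ vanishes for $s>1$, and the finite measure $\mu_x$ vanishes near $k=0$. Taking the Laplace transform over $s>1$ shows that $\int e^{ik}(k+z)^{-1}\,d\mu_x(k)=0$ for $\operatorname{Im}z>0$. This Cauchy transform is holomorphic across an interval around $0$. It therefore vanishes in both half planes, and $\mu_x=0$.

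Thus $\Psi_\zeta$ solves the Euclidean wave equation and vanishes in $\{x\cdot y>0\}\times\R$. By Holmgren's theorem $\Psi_\zeta=0$. Since $\zeta$ was arbitrary, $\mu$ is supported in $\{\eta=0\}$. On this part of the cone, $\xi=-ke$ or $\xi=-ke+2k(e\cdot y)y$. These lines have measure zero because $n\ge2$, so $\beta=0$.
\end{proof}

\section{Potential recovery with one measurement}\label{s4}

Assume the hypotheses of Theorem \ref{thm1}, and set
\[
t_*=\max_{\ol B}\omega,\qquad T_1=t_*+1+T_0,\qquad I=[T_1,T_1+2T_0],\qquad T=T_1+2T_0+1.
\]
Fix $y\in\p B$, and let $t_0=\omega(y)$ and $e=X(y)$. Choose a real nonzero $\eta\in C_c^\infty(\{x\cdot y<0\})$ and put
\[
h_\lambda(x)=\eta(\lambda(x-y)).
\]
For any $\delta>0$ we have $h_\lambda\in\D_\delta$ when $\lambda$ is large.

\begin{prop}\label{key}
Let $N>n/2+3$ be an integer. Suppose that, along a sequence $\lambda\to\infty$, the potentials $b_\lambda,q_\lambda,p_\lambda\in\D$ satisfy:
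\begin{enumerate}
\item[(i)] $b_\lambda$ is bounded in $\D$, and $\|q_\lambda-b_\lambda-\lambda^{-N}h_\lambda\|_{L^\infty}\le\lambda^{-2N}$;
\item[(ii)] $f_\lambda=p_\lambda-q_\lambda$ converges uniformly to a function $f$;
\item[(iii)] $\mathcal F_T(p_\lambda)=\mathcal F_T(q_\lambda)$.
\end{enumerate}
Then $J_yf=0$.
\end{prop}

\begin{proof}
We write $b,q,p$ for $b_\lambda,q_\lambda,p_\lambda$. All three are bounded in $L^\infty$. Estimates are for $t\le T$, with constants independent of $\lambda$. Fix a real nonzero $\rho\in C_c^\infty((0,1))$, and let
\[
W_q(x,t)=\int U_q(x,t-t')\rho(\lambda t')\,dt',\qquad D=\lambda^{-1}\p_t.
\]
Define $W_b$ and $W_p$ likewise. These are smooth solutions with incident wave $\rho(\lambda(t-x\cdot\theta))$.

\smallskip
\emph{Step 1: expansion of $W_q$.} By Lemma \ref{rep}, for $x\in\ol B$ and $k\ge0$,
\begin{equation}\label{Wb}
D^kW_b=a\rho^{(k)}(\lambda s)+r_k,\qquad
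r_k=\begin{cases}0,&s\le0,\\ O(\lambda^{-1}),&0\le s\le1/\lambda,\\ O(\lambda^{-k-1}),&s\ge1/\lambda.\end{cases}
\end{equation}
Indeed $r_k=\int_0^su_b(x,s-s')\rho^{(k)}(\lambda s')\,ds'$ for $s\ge0$, and for $s\ge1/\lambda$ we can integrate by parts $k$ times.

Write $W_q=W_b+\lambda^{-N}Y+R$, where $Y$ and $R$ vanish for $t<-1$ and
\begin{align*}
(\Box+b)Y&=-h_\lambda W_b,\\
(\Box+q)R&=-(q-b-\lambda^{-N}h_\lambda)W_b-\lambda^{-N}(q-b)Y.
\end{align*}
The operator $D$ commutes with both equations. Energy estimates, \eqref{Wb} and (i) give
\begin{equation}\label{YR}
\|D^kY(t)\|_{L^2}\le C_k,\qquad\|D^kR(t)\|_{L^2}\le C_k\lambda^{-2N}.
\end{equation}

Now split the source $h_\lambda W_b$ by a fixed cutoff in $t$. The first part is supported in $t\le t_*+1$ and is bounded in $L^2$. By \eqref{huy}, its contribution to $Y$ has bounded derivatives of every order in $B\times I$. The second part is supported in $t\ge t_*+1/2$, and by \eqref{Wb} all its time derivatives are bounded. Hence $\|\p_t^kY(t)\|_{L^2(B)}\le C_k$ for $t\in I$. Together with \eqref{Wb} and \eqref{YR}, this yields
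\begin{equation}\label{late}
\|D^kW_q(t)\|_{L^2(B)}\le C_k(\lambda^{-k}+\lambda^{-2N}),\qquad t\in I.
\end{equation}

\smallskip
\emph{Step 2: the difference at late times.} By (iii) and Lemma \ref{ext}, $w=W_p-W_q$ is supported in $\ol B$ for $t<T$. It vanishes for $t<-1$ and solves
\begin{equation}\label{weq}
(\Box+p)w=-f_\lambda W_q.
\end{equation}
Put $m_k=\sup_{t\in I}\|D^kw(t)\|_{L^2}$ and $\mu_k=m_k+\lambda^{-k}+\lambda^{-2N}$. The energy estimate gives $m_0\le C$.

Let $v=D^kw$. By \eqref{late} and \eqref{weq}, $\|\Box v(t)\|_{L^2}\le C_k\mu_k$ on $I$. Thus $v$ and $\p_t^2v$, and so also $\p_tv$, are $O(\mu_k)$ in $H^{-2}$, uniformly on $I$. Given $t\in I$, choose $t'\in I$ with $|t-t'|=T_0$, and apply Duhamel's formula for $\Box$ starting from $t'$. The Cauchy data at time $t'$ are supported in $\ol B$. So \eqref{huy} with zero potential, and the energy estimate for the source term, give
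\[
\|\p_tv(t)\|_{L^2(B)}\le C_k\mu_k.
\]
This says that $\lambda m_{k+1}\le C_k\mu_k$. By induction,
\begin{equation}\label{mk}
m_k\le C_k(\lambda^{-k}+\lambda^{-2N}).
\end{equation}

\smallskip
\emph{Step 3: testing behind the front.} Let $G\in C_c^\infty(\mathcal W)$ be real, and let $V$ be the forward solution of $(\Box+p)V=G_\lambda$. Energy estimates give
\[
\|\p_tV(t)\|_{L^2}\le C,\qquad\|\p_t^2V(t)\|_{L^2}\le C\lambda.
\]
For large $\lambda$, the source $G_\lambda$ is supported where $x\in B'\setminus\ol B$ and $s>1/\lambda$. By \eqref{lip} and finite speed of propagation,
\begin{equation}\label{supp}
V=0\quad\text{for }x\in\ol B,\ s\le1/\lambda.
\end{equation}

Let $\chi(t)$ equal $1$ for $t\le T_1$ and $0$ for $t\ge T_1+2T_0$, and put $K=2N+1$. Apply $D^K$ to \eqref{weq}, multiply by $\chi\p_tV$, and integrate by parts. The supports of $\chi w$ and $G_\lambda$ are disjoint, so
\[
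-\iint\chi f_\lambda\,D^KW_q\,\p_tV=\iint D^Kw\,(2\chi'\p_t^2V+\chi''\p_tV)=O(\lambda^{1-2N})
\]
by \eqref{mk}. Insert $W_q=W_b+\lambda^{-N}Y+R$ on the left. The term with $W_b$ is $O(\lambda^{-2N})$ by \eqref{Wb} and \eqref{supp}. The term with $R$ is $O(\lambda^{-2N})$ by \eqref{YR}. Therefore
\begin{equation}\label{pair}
\iint\chi f_\lambda\,D^KY\,\p_tV=O(\lambda^{1-N}).
\end{equation}

\smallskip
\emph{Step 4: the limit.} Set
\[
Z=-a(y)^{-1}\lambda^{1+n/2}D^{K-1}Y,\qquad F(x,t)=\eta(x)\rho^{(K-1)}(t-e\cdot x).
\]
On the support of $h_\lambda$ we have $a=a(y)+O(\lambda^{-1})$ and $s=t-t_0-e\cdot(x-y)+O(\lambda^{-2})$. Hence \eqref{Wb} gives $(\Box+b)Z=F_\lambda+o(1)$ in $L^1_tL^2_x$. By \eqref{pair},
\[
\iint\chi f_\lambda\,\p_tZ\,\p_tV=O(\lambda^{3+n/2-N})\to0.
\]
Since $\p_tZ$ and $\p_tV$ are bounded in $L^2$, we may replace $f_\lambda$ by $f$. Lemma \ref{lim} now gives
\[
\re\int J_yf\,\tilde F\,\ol{\tilde G}\,d\xi=0\quad\text{for all real }G\in C_c^\infty(\mathcal W).
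\]
This means that the function $\Psi$ of Lemma \ref{wedge}, with $\beta=(J_yf)\tilde F\in L^1$, vanishes in $\mathcal W$. Hence $(J_yf)\tilde F=0$. Finally,
\[
\tilde F(\xi)=\hat\eta(\xi-|\xi|e)\,\widehat{\rho^{(K-1)}}(-|\xi|).
\]
Both factors are real analytic in $\R^n\setminus0$. Neither vanishes identically, since the two Fourier transforms are nonzero entire functions and the image of $\xi\mapsto\xi-|\xi|e$ contains an open set. So $\tilde F\ne0$ almost everywhere, and $J_yf=0$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The first statement is the case $\mathcal K=\{0\}$, $\delta=1$ of the second. For the second we may assume that $\mathcal K$ is compact.

For $y\in\p B$ and an integer $M\ge1$, let $\mathcal A_{y,M}$ be the set of $h\in\D_\delta$ for which there are $q\in\mathcal K+h$ and $p\in\D$ with
\begin{equation}\label{bad}
\mathcal F_T(p)=\mathcal F_T(q),\qquad\|p\|_{C^1}\le M,\qquad\sup|J_y(p-q)|\ge1/M.
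\end{equation}
If $\mathcal K+h\not\subset\mathcal G$, then some $q\in\mathcal K+h$ has the same data as some $p\ne q$. By \eqref{xray}, $J_y(p-q)\ne0$ for all $y$ in a nonempty open subset of $\p B$. Thus $h\in\mathcal A_{y,M}$ for some $M$ and some $y$ in a fixed countable dense set. It remains to prove that each $\mathcal A_{y,M}$ is nowhere dense.

Suppose that $\mathcal A_{y,M}$ is dense in a nonempty open set $O\subset\D_\delta$, and pick $h_0\in O$. For some $k$, the set $O$ contains a $C^k$ ball around $h_0$. Fix an integer $N>\max(k,n/2+3)$. Then $h_0+\lambda^{-N}h_\lambda\in O$ for large $\lambda$. So we can choose $h^{(\lambda)}\in\mathcal A_{y,M}$ with
\[
\|h^{(\lambda)}-h_0-\lambda^{-N}h_\lambda\|_{L^\infty}\le\lambda^{-2N}.
\]
Let $q_\lambda\in\mathcal K+h^{(\lambda)}$ and $p_\lambda$ be as in \eqref{bad}, and put $b_\lambda=q_\lambda-h^{(\lambda)}+h_0\in\mathcal K+h_0$. By the Arzel\`a--Ascoli theorem, $p_\lambda-q_\lambda$ converges uniformly along a subsequence. Its limit $f$ satisfies $\sup|J_yf|\ge1/M$, which contradicts Proposition \ref{key}.
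\end{proof}

\section{Carleman estimates}\label{s5}

Assume \eqref{cvx}, and fix $\psi$ and $\kappa>0$ with $d\psi\ne0$ and $\nabla^2\psi\ge2\kappa g$ in $\ol B$. We work in $Q=\ol B\times[0,S]$, in the coordinates $(x,s)$ of a direction without caustics. Put
\[
\phi(x,s)=\psi(x)-\beta s^2,\qquad\beta=4(\max\psi-\min\psi+1)/S^2.
\]
Then
\begin{equation}\label{top}
\phi\le\min\psi-1\quad\text{for }s\ge S/2.
\end{equation}

Let $\ol g=-dt^2+g$, with product $[\,\cdot\,,\cdot\,]$, connection $\bn$ and wave operator $\ol\Delta=-\Box$. The form $\bn^2\psi-\kappa\ol g\ge\kappa(dt^2+g)$ is positive definite. The first and second derivatives of $\beta s^2$ are $O(1/S)$ in $Q$. We may therefore fix $S$, depending only on the geometry, so that
\begin{equation}\label{pc}
\bn^2\phi-\kappa\ol g\ \text{ is positive definite and }\ [\bn\phi,\bn\phi]>0\quad\text{in }Q.
\end{equation}
One $S$ serves for any finite set of directions. After adding a constant to $\psi$ we have $\phi\ge0$ in $Q$.

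From now on $\lambda$ and $\sigma$ are large parameters with $\sigma\ge\lambda$, and constants are independent of both. Set
\[
\ell=\sigma e^{\lambda\phi},\qquad\tau=\lambda\ell\ge\lambda^2.
\]
Derivatives of $\ell$ of order $k\ge1$ are $O(\lambda^{k-1}\tau)$. Call a real smooth function on $Q$ \emph{admissible} if it vanishes to infinite order on $\p B\times[0,S]$ and vanishes near $s=S$. For admissible $z$, write $|\p z|^2=z_s^2+|dz|^2$ and
\[
\mathcal I(z)=\int_Qe^{2\ell}\big(\tau|\p z|^2+\lambda\tau^3z^2\big).
\]
With $v=e^\ell z$, this is comparable to $\int_Q(\tau|\p v|^2+\lambda\tau^3v^2)$.

For a vector field $X$ and a function $v$ on $B$, define
\[
\mathcal B(X,v)=\big(|dv|^2-(|d\ell|^2-2\kappa\tau)v^2\big)X\ell-\big(2\langle d\ell,dv\rangle+(\Delta\ell-2\kappa\tau)v\big)Xv,
\]
where $\ell$ and $\tau$ are evaluated at $s=0$. These values do not depend on the direction $\theta$, and \emph{$\mathcal B$ is linear in $X$}. The following is the usual Carleman estimate with two parameters (see \cite{BY}), with the boundary term made explicit.

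\begin{lem}\label{carl}
There is $c>0$ such that for large $\lambda$ and admissible $z$,
\[
c\,\mathcal I(z)+\int_{s=0}\mathcal B(X,e^\ell z)\le\int_Qe^{2\ell}|\Box z|^2.
\]
\end{lem}

\begin{proof}
Put $v=e^\ell z$, $\mu=2\kappa\tau$, $\alpha=\ol\Delta\ell-\mu$ and $\gamma=[\bn\ell,\bn\ell]-\mu$. Then $e^\ell\ol\Delta z=P_1+P_2$, where
\[
P_1=\ol\Delta v+\gamma v,\qquad P_2=-2[\bn\ell,\bn v]-\alpha v.
\]
With $E=P_2\bn v+([\bn v,\bn v]-\gamma v^2)\bn\ell$, the product rule gives
\[
P_1P_2=\divr E+(2\bn^2\ell-\mu\ol g)(\bn v,\bn v)+\big([\bn\gamma,\bn\ell]+\mu\gamma\big)v^2+v[\bn\alpha,\bn v].
\]
Here
\begin{align*}
2\bn^2\ell-\mu\ol g&=2\tau(\bn^2\phi-\kappa\ol g)+2\lambda\tau\,\bn\phi\otimes\bn\phi,\\
[\bn\gamma,\bn\ell]+\mu\gamma&=2\lambda\tau^3[\bn\phi,\bn\phi]^2+O(\tau^3),\\
|v[\bn\alpha,\bn v]|&\le C\tau^2|v||\p v|\le C\lambda^{-1/2}(\tau|\p v|^2+\lambda\tau^3v^2).
\end{align*}
By \eqref{pc}, for large $\lambda$,
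\[
e^{2\ell}|\Box z|^2\ge P_1P_2\ge\divr E+c(\tau|\p v|^2+\lambda\tau^3v^2).
\]

The integral of $\divr E$ over $Q$ equals $-\int_{s=0}[\bn s,E]$. Since $\bn s=-X$,
\[
-[\bn s,E]=P_2Xv+([\bn v,\bn v]-\gamma v^2)X\ell.
\]
On $s=0$ we have $\ell_s=0$. There $\ol\Delta\ell=\Delta\ell$, $[\bn\ell,\bn\ell]=|d\ell|^2$, and
\[
[\bn\ell,\bn v]=\langle d\ell,dv\rangle-v_sX\ell,\qquad[\bn v,\bn v]=|dv|^2-2v_sXv.
\]
The two terms containing $v_s$ cancel, which leaves $\mathcal B(X,v)$.
\end{proof}

\begin{lem}\label{trace}
For admissible $z$,
\[
\int_{s=0}e^{2\ell}\big(|dz|^2+\lambda^{1/2}\tau^2z^2\big)\le C\,\mathcal I(z)+C\int_Qe^{2\ell}|\Box z|^2.
\]
\end{lem}

\begin{proof}
With $v=e^\ell z$,
\[
\int_{s=0}\tau^2v^2=-\int_Q\p_s(\tau^2v^2)\le C\int_Q(\tau^2|v||v_s|+\lambda\tau^2v^2)\le C\lambda^{-1/2}\mathcal I(z).
\]
Similarly, after an integration by parts in $x$,
\[
\int_{s=0}e^{2\ell}|dz|^2=\int_Qe^{2\ell}\big(-2\ell_s|dz|^2+4\langle d\ell,dz\rangle z_s+2z_s\Delta z\big).
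\]
By \eqref{box}, $\Delta z=2Lz_s-\Box z$. Also $\int e^{2\ell}z_sLz_s=-\int e^{2\ell}(X\ell)z_s^2$. So the right-hand side is at most $C\int_Qe^{2\ell}(\tau|\p z|^2+|\Box z|^2)$.
\end{proof}

The last estimate controls the commutator of $\Box$ and $L$.

\begin{lem}\label{ell}
For admissible $w$,
\begin{gather}
\int_Qe^{2\ell}\tau^4w^2\le C\int_Qe^{2\ell}\tau^3|Lw|^2,\label{tr}\\
\int_Qe^{2\ell}\big(|\nabla^2w|^2+|dw|^2+w^2\big)\le C\int_Qe^{2\ell}\big(|\Delta w|^2+\tau^3|Lw|^2\big).\label{h2}
\end{gather}
\end{lem}

\begin{proof}
Fix $s$ and integrate over $B$. Let $k=\ell+\frac32\log\tau$ and $v=e^kw$. The function $k$ is a convex function of $\psi$ with derivative at least $\tau$. Since $\nabla_XX=0$, it follows that $X^2k=\nabla^2k(X,X)\ge2\kappa\tau$. Hence
\[
\int e^{2k}|Lw|^2=\int|Lv-(Xk)v|^2\ge-2\int(Xk)\,vLv=\int(X^2k)v^2\ge2\kappa\int\tau v^2,
\]
which gives \eqref{tr}.

An integration by parts and the Cauchy--Schwarz inequality give
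\[
\int e^{2\ell}\tau^2|dw|^2\le C\int e^{2\ell}(|\Delta w|^2+\tau^4w^2).
\]
Combining this with the elliptic estimate $\|e^\ell w\|_{H^2}\le C\|\Delta(e^\ell w)\|_{L^2}$, we obtain the same bound for $\int e^{2\ell}|\nabla^2w|^2$. Now \eqref{h2} follows from \eqref{tr}.
\end{proof}

\section{Potential recovery with several measurements}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm2}]
An index $j$ refers to the direction $\theta_j$. Each wave is written in its own coordinates $(x,s)\in Q$, so that $\ell(x,s)$ is the same function for all $j$. Take $T>S+\max_j\sup\omega_j$. Constants below may depend on $q_1$ and $q_2$.

Let $f=q_1-q_2$. Choose $\chi(s)$ equal to $1$ for $s\le S/2$ and $0$ near $s=S$, and set
\[
w_j=\chi\,(u_{q_1,j}-u_{q_2,j}),\qquad z_j=\nu_jL_jw_j,\qquad\nu_j=-2\sqrt{c_j}/a_j.
\]
By Lemmas \ref{rep} and \ref{ext}, these functions are admissible and satisfy
\begin{equation}\label{wj}
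(\Box+q_1)w_j=-fu_{q_2,j}\ \text{ for }s\le S/2,\qquad z_j(x,0)=\sqrt{c_j}\,f.
\end{equation}
Put $F=e^{\ell(\,\cdot\,,0)}f$ and
\[
\mathcal I=\sum_j\mathcal I(z_j),\qquad
\mathcal J=\int_{s=0}\big(|dF|^2+\lambda^{1/2}\tau^2F^2\big),\qquad
\mathcal R=\int_{Q\cap\{s\ge S/2\}}e^{2\ell}.
\]

We first estimate the boundary terms. By \eqref{wj}, on $s=0$,
\[
\mathcal B(X_j,e^\ell z_j)=\mathcal B(c_jX_j,F)+O\big(\tau|F||dF|+\lambda\tau F^2\big).
\]
By \eqref{bal} and the linearity of $\mathcal B$, the main terms sum to zero. The error terms have integral $O(\lambda^{-1/4}\mathcal J)$. So Lemma \ref{carl}, summed over $j$, and Lemma \ref{trace}, applied to $z_1$, give
\begin{equation}\label{IJ}
\mathcal I+\mathcal J\le C\lambda^{-1/4}\mathcal J+C\sum_j\int_Qe^{2\ell}|\Box z_j|^2.
\end{equation}

Next we estimate the last sum, omitting the index $j$. By \eqref{box},
\[
\Box z=\nu L\Box w+2(X\nu)\p_sLw-[\Delta,\nu L]w,\qquad\Delta w=2\p_sLw-\Box w.
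\]
Here $\p_sLw=z_s/\nu$, and $[\Delta,\nu L]$ is a second order operator in $x$. For $s\le S/2$, \eqref{wj} therefore gives
\begin{align*}
|\Box z|&\le C\big(|f|+|df|+|z_s|+|\nabla^2w|+|dw|+|w|\big),\\
|\Delta w|&\le C\big(|f|+|z_s|+|w|\big).
\end{align*}
For $s\ge S/2$ the left-hand sides are bounded by a constant. Using both parts of Lemma \ref{ell}, we obtain
\[
\int_Qe^{2\ell}|\Box z|^2\le C\int_Qe^{2\ell}\big(z_s^2+\tau^3z^2+f^2+|df|^2\big)+C\mathcal R.
\]
The terms with $z$ are at most $C\lambda^{-1}\mathcal I$. Since $\phi\ge0$, we have $\ell(x,0)-\ell(x,s)\ge\sigma\lambda\beta s^2$. Hence
\[
\int_0^Se^{2\ell(x,s)}\,ds\le C(\sigma\lambda)^{-1/2}e^{2\ell(x,0)}\le C\lambda^{-1}e^{2\ell(x,0)},
\]
and the terms with $f$ are at most $C\lambda^{-1}\mathcal J$.

Thus \eqref{IJ} becomes
\[
\mathcal I+\mathcal J\le C\lambda^{-1/4}(\mathcal I+\mathcal J)+C\mathcal R.
\]
Fix $\lambda$ so large that the first term on the right can be absorbed. Then $\mathcal J\le C\mathcal R$, and \eqref{top} gives
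\[
\exp\big(2\sigma e^{\lambda\min\psi}\big)\int_Bf^2\le C\exp\big(2\sigma e^{\lambda(\min\psi-1)}\big).
\]
Letting $\sigma\to\infty$, we conclude that $f=0$.
\end{proof}

\appendix
\section{On the geometric conditions}\label{sA}

\begin{lem}\label{hull}
Suppose that for each $x\in\ol B$, the origin is an interior point of the convex hull of $X_1(x),\dots,X_m(x)$. Then \eqref{bal} holds for some smooth positive $c_j$.
\end{lem}

\begin{proof}
The linear map $c\mapsto\sum c_jX_j(x)$ is onto, so its kernel depends smoothly on $x$. At any point $x_0$ the kernel contains a vector with positive entries. Projecting this vector onto the kernel at $x$ gives a smooth positive solution near $x_0$. These local solutions can be combined by a partition of unity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Here $X_j=\theta_j$. Take constant weights and discard the directions with weight zero. The function $\psi=|x-x_0|^2$, with $x_0\notin\ol B$, satisfies \eqref{cvx}.

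(b) For $|t|\le3$ the map $\Phi_{\theta_j}$ is $C^1$-close to $(z,t)\mapsto z+t\theta_j$, and at other times the rays are outside $\{|x|<2\}$. So \eqref{nc} holds and $X_j$ is close to $\theta_j$. The function $\psi$ from (a) remains strictly convex, and Lemma \ref{hull} applies.

(c) By \eqref{cvx} the metric is nontrapping, so every geodesic is a straight line in the far past. Each unit vector at $x\in\ol B$ therefore equals $X_\theta(x)$ for some $\theta$. Choose finitely many directions for which the condition of Lemma \ref{hull} holds at $x$. It then holds near $x$, and it is preserved when directions are added. The claim follows by compactness of $\ol B$.

(d) We show that \eqref{nc} implies \eqref{cvx} when $n=2$. In the coordinates $(z,t)=\Phi_\theta^{-1}(x)$ we have $g=\alpha^2dz^2+dt^2$ with $\alpha>0$. Let $\varphi=z+\varepsilon e^{Kt}$. The kernel of $d\varphi$ is spanned by $v=\p_t-\varepsilon Ke^{Kt}\p_z$. Since $\Gamma^z_{tt}=\Gamma^t_{tt}=0$ and $\Gamma^z_{zt}=\alpha_t/\alpha$,
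\[
\nabla^2\varphi(v,v)=\varepsilon Ke^{Kt}(K+2\alpha_t/\alpha)+O(\varepsilon^2).
\]
This is positive on $\ol B$ if we first take $K$ large and then $\varepsilon>0$ small. For large $\mu$, the function $e^{\mu\varphi}$ is then strictly convex and has no critical points.
\end{proof}

\end{document}
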